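\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\begin{document}
\title[Self-similar blow-up for aggregation equations]{Universal Self-Similar Blow-up of the Second Kind for Aggregation Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the first singularity of the aggregation equation with attractive potential $|x|^a/a$, $2-d<a<2$, for smooth, compactly supported, radially nonincreasing data. Computations of Huang and Bertozzi indicate that it is self-similar, with a universal exponent that no conservation law determines. For all these potentials we prove that no mass concentrates at the blow-up time, and that a smooth self-similar solution of the second kind exists. For $a\le 4-d$ we prove the full picture: the exponent and the profile are unique, and every such solution converges to the profile at a power rate. This covers all exponents in dimensions one and two, and the potential $|x|$ in dimension three.
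\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the way in which smooth solutions of the aggregation equation break down. The unknown is a density $\rho(t,x)\ge0$ on $\R^d$, $d\ge1$, solving
\begin{equation}\label{main}
\left\{\begin{array}{l}
\pa_t\rho+\nabla\cdot(\rho u)=0,\qquad u=-\nabla W*\rho,\\[2pt]
\rho(0,x)=\rho^0(x),
\end{array}\right.
\qquad W(x)=\frac{|x|^a}{a},\quad 2-d<a<2,
\end{equation}
where $|x|^0/0$ means $\log|x|$. Throughout we write
\[
\kappa=2-a,\qquad \sigma=d+a-2,\qquad\text{so that}\quad \Delta W=\sigma|x|^{-\kappa},\quad \kappa+\sigma=d.
\]
Equations of this type model granular media and biological swarms \cite{BCP,MEK}. The exponents in \eqref{main} are those for which the force is not Lipschitz at the origin but is less singular than the Newtonian force.

The Cauchy problem is locally well posed in $L^1\cap L^p$ for $p>d/\sigma$ \cite{BLR,CCH}, and solutions blow up in finite time \cite{BCL}. They can be continued as measures when $a\ge1$ \cite{CDFLS}, and for all our exponents when the data are radially nonincreasing \cite{BGL}. Campos Pinto, Carrillo, Charles and Choi \cite{CCCC} proved that a linearly transformed particle method converges for these potentials before the blow-up time $T$. They also used the method to follow the approach to the singularity for $d=1$, $a=3/2$. None of these theorems says what the solution looks like at time $T$.

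The scaling of \eqref{main} allows self-similar solutions
\begin{equation}\label{ss}
\rho(t,x)=\frac1{(T-t)^{\alpha}}\,U\Big(\frac{x}{(T-t)^\beta}\Big),\qquad \alpha=\sigma\beta+1,
\end{equation}
for any $\beta>0$. Conservation of a finite mass would force $\beta=1/\kappa$. Solutions with that exponent were studied in \cite{BCL,Dong}, where it is shown in several cases that they must be singular measures, such as collapsing spheres. Huang and Bertozzi \cite{HB1,HB2} found numerically that smooth radial solutions behave differently. They approach \eqref{ss} with an exponent $\beta>1/\kappa$ that depends only on $d$ and $a$. The profile has infinite mass, and at time $T$ the density has an integrable power singularity instead of a Dirac mass. This is self-similarity of the second kind in the sense of Barenblatt \cite{Bar}. For $W=|x|$ in odd dimensions, the exponent was later computed by a shooting method \cite{HWB}. To our knowledge, neither the existence of the profile, nor its uniqueness, nor the convergence towards it has been proved for any $a$ in \eqref{main}.

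We call $\rho^0$ \emph{admissible} if it belongs to $C_c^\infty(\R^d)$ and is nonnegative, radially nonincreasing and not identically zero. For every $d$ and every $a$ in \eqref{main}, we show that admissible solutions concentrate no mass at time $T$ (Theorem~\ref{thmrate}) and that a smooth profile with $\beta>1/\kappa$ exists (Theorem~\ref{thmex}). Our main results concern the range $a\le4-d$. There the exponent is unique and the profile is unique up to scaling (Theorem~\ref{thmuniq}). Moreover, every admissible solution satisfies, for some $\mu,\delta>0$,
\begin{equation}\label{result}
\rho(t,x)=\frac{\mu^\sigma}{(T-t)^{\alpha}}\,U\Big(\frac{\mu x}{(T-t)^\beta}\Big)\Big[1+O\big((T-t)^\delta+|x|^\delta\big)\Big]
\end{equation}
as $(t,x)\to(T,0)$ (Theorem~\ref{thmconv}). This establishes the scenario of \cite{HB1,HB2} for admissible data for all $a$ when $d=1,2$, and for $-1<a\le1$ when $d=3$. When $d\ge3$ and $a>4-d$, we do not prove uniqueness or convergence. We do not treat non-radial data.

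No smallness or nondegeneracy of the data is assumed in \eqref{result}. The Newtonian endpoint $a=2-d$ behaves differently. There the density solves a Riccati equation along characteristics \cite{BLL}, and a maximum of the form $1-|x|^k$ leads to $\beta=1/k+1/d$. In our range the nonlocal interaction erases this information, even for data that are constant near the origin.

Several tools come from earlier work. Preservation of radial monotonicity is due to Bertozzi, Garnett and Laurent \cite{BGL}. Schauder's theorem has been used to build monotone blow-up profiles for other nonlocal transport equations, see \cite{HQWW}. Our uniqueness proof compares the steepness of two profiles, in the spirit of \cite{KPP}, and our decay estimate adapts the weighted proof of Harris' theorem in \cite{HM}. The main new ingredient is a quantity that obeys a maximum principle along the nonlinear flow and is constant on self-similar solutions. Its limit selects the exponent, which therefore need not be known in advance.

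Section 2 contains the radial formulation and the properties of the kernels. Section 3 gives the blow-up rate and rules out concentration. The profiles are constructed and classified in Section 4, and convergence is proved in Section 5. The regularity estimates are collected in the Appendix.

\section{Preliminaries}

We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ if also $g\lesssim f$. The positive constants $c,C,\delta$ may change from line to line. They depend on $d$ and $a$, and on the initial datum or profile under consideration, but never on time.

\subsection{Basic properties of radial flows}

We regard radial functions as functions of $y=\log|x|$, so that the origin is $y=-\infty$. Let $s_d$ be the area of the unit sphere. For a radially nonincreasing $\rho\ge0$ with $0<\int|x|^{-\kappa}\rho\,dx<\infty$, set
\[
m(y)=\int_{|x|<e^y}\rho\,dx,\qquad h=\sigma|x|^{-\kappa}*\rho,\qquad v(y)=\frac1d\fint_{|x|<e^y}h\,dx,\qquad g=-\pa_yv.
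\]
By the divergence theorem, $u=-vx$ and $h=dv-g$. For slowly decaying $\rho$ we take $u=-vx$ as the definition of the velocity. Particles move according to $\dot y=-v$. With $D=\pa_t-v\pa_y$, equation \eqref{main} gives
\begin{equation}\label{radial}
Dm=0,\qquad D\rho=h\rho .
\end{equation}
The rate of compression at the origin is
\[
A=v(-\infty)=\frac\sigma d\int|x|^{-\kappa}\rho\,dx,\qquad\text{and we put}\quad \hat v=\frac vA,\quad \hat g=\frac gA,\quad\hat h=\frac h{dA}.
\]
Two probability measures on the $y$-axis record which scales contribute to $A$:
\[
\omega(y)\,dy=\frac{\sigma}{dA}e^{-\kappa y}dm=\frac{\sigma s_d}{dA}e^{\sigma y}\rho\,dy,\qquad d\pi=\frac{s_d}{dA}e^{\sigma y}(-d\rho).
\]
They are related by $\omega(y)=\sigma\int_{(y,\infty)}e^{\sigma(y-y')}d\pi(y')$. In other words, if $Y$ has law $\pi$ and $E$ is an independent exponential variable of rate $\sigma$, then $Y-E$ has law $\omega$. With $\Omega(y)=\int_{-\infty}^y\omega$, it follows that
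\begin{equation}\label{omega}
\omega\le\sigma\Omega\le\sigma,\qquad \pi((-\infty,y])\le\Omega(y).
\end{equation}

\subsection{The radial kernels}

Put $\varsigma=\min(\sigma,1/2)$ and $Z(s)=\min(e^{2s},e^{-\kappa s})$. Let $\mathbf e_1$ be the first coordinate vector, and define
\[
G(s)=\fint_{|x|<e^s}|x-\mathbf e_1|^{-\kappa}dx\approx\min(1,e^{-\kappa s}),\qquad \chi=\kappa G+G'.
\]
Fubini's theorem and an integration by parts give
\begin{equation}\label{vG}
v(y)=\frac\sigma d\int G(y-y')e^{-\kappa y'}dm(y')=\G m(y),
\end{equation}
where
\[
\G F(y)=\int j(y,y')F(y')\,dy',\qquad j(y,y')=\frac\sigma d\,\chi(y-y')e^{-\kappa y'}.
\]

\begin{lem}\label{lemker}
{\rm(i)} We have $\chi(s)=e^{-(\kappa+2)s}\chi(-s)$. For $s<0$,
\[
\chi(s)\ge c,\qquad|\chi(s)-\kappa|\lesssim e^{2s}(1+|s|^{\varsigma-1}),\qquad|\chi'(s)|\lesssim e^{2s}(1+|s|^{\varsigma-2}).
\]
{\rm(ii)} If $\sigma\le2$, that is $a\le4-d$, then $\chi'\ge0$ and $\chi\ge\kappa$ on $(-\infty,0)$.

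\noindent{\rm(iii)} We have $\hat h=H*\pi$ and $\hat v=\Theta*\pi$, where $H$ and $\Theta$ decrease from $1$ to $0$ and
\[
-H'(s)=\tfrac\sigma d\,e^{2s}\chi(s),\qquad -\Theta'\approx Z.
\]
\end{lem}

\begin{proof}
Let $\Phi(r,r')=\fint_{S^{d-1}}|r\theta-r'\mathbf e_1|^{-\kappa}\theta_1\,d\theta$. Differentiating $\fint_{|x|<r}|x-r'\mathbf e_1|^{-\kappa}dx$ in $r'$ and using the divergence theorem, we find $\chi(s)=de^{-s}\Phi(e^s,1)$. The function $\Phi$ is symmetric and homogeneous of degree $-\kappa$, which gives the identity in (i). Pairing $\theta$ with its reflection in $\{\theta_1=0\}$ shows that $\Phi(r,1)$ is positive, and bounded below near $r=1$. The upper bounds near $s=0$ follow from $|r\theta-\mathbf e_1|\gtrsim|1-r|+|\theta-\mathbf e_1|$.

For $r<1$, the mean of $|x-\mathbf e_1|^{-\kappa}$ over the sphere $|x|=r$ is ${}_2F_1(\frac\kappa2,1-\frac\sigma2;\frac d2;r^2)$. See for instance \cite[Section 3]{FM}; for $d=1$ this is the binomial series. Passing to $G$ and then to $\chi$ multiplies the coefficient of $r^{2n}$ by $d/(d+2n)$ and by $\kappa+2n$. Hence
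\[
\chi(s)=\kappa\sum_{n\ge0}\frac{(1+\kappa/2)_n(1-\sigma/2)_n}{(1+d/2)_n\,n!}\,e^{2ns},\qquad s<0.
\]
This completes (i). It also gives (ii), since all coefficients are nonnegative when $\sigma\le2$.

If $\rho$ is the indicator of the unit ball, then $h(-\infty)=s_d$ and $-\pa_yh=\sigma s_d\,e^y\Phi(1,e^y)$. This defines $H=h/s_d$ and gives the formula for $H'$. Averaging over balls yields $\Theta(s)=d\int_{-\infty}^se^{-d(s-s')}H(s')\,ds'$. Then $-\Theta'\approx Z$ follows from (i) and $\kappa<d$. A general $\rho$ is a superposition of indicators of balls, which proves (iii).
\end{proof}

We shall often use the following consequences of \eqref{vG} and Lemma~\ref{lemker}:
\begin{gather}
\hat g\approx Z*\pi,\qquad 0<g<dv,\qquad \hat h\le\hat v,\label{gv}\\
e^{-\kappa(z-y)}g(y)\lesssim g(z)\lesssim e^{2(z-y)}g(y)\quad\text{for }z\ge y,\label{harnack}\\
A\omega\approx e^{\sigma y}\rho\lesssim e^{-\kappa y}m\lesssim v,\qquad 1-\Omega\lesssim\hat v.\label{vlow}
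\end{gather}
The restriction $a\le4-d$ enters only through Lemma~\ref{lemker}(ii) and the next lemma.

\begin{lem}\label{lemsign}
Let $\sigma\le2$ and $\Gamma(y,y')=\pa_y\big(j(y,y')/v(y)\big)$. Then
\[
\Gamma(y,y')\ge j(y,y')\frac{g(y)}{v(y)^2}>0\quad\text{for }y'>y,\qquad\Gamma(y,y')<0\quad\text{for }y'<y.
\]
If $F$ is Lipschitz near $y$, $F(y)=0$ and $e^{-\kappa y'}F\in L^1$, then
\begin{equation}\label{diff}
\pa_y\Big(\frac{\G F}{v}\Big)(y)=\int\Gamma(y,y')F(y')\,dy'.
\end{equation}
\end{lem}

\begin{proof}
We have
\[
\Gamma=\frac jv\Big(\frac{\chi'}{\chi}(y-y')+\frac gv(y)\Big).
\]
For $s<0$ we know that $\chi'(s)\ge0$. For $s>0$, Lemma~\ref{lemker}(i) gives $\chi'(s)/\chi(s)\le-(\kappa+2)\le-d$, whereas $g/v<d$. This proves the signs. In a difference quotient with step $\epsilon$, the region $|y'-y|\le2|\epsilon|$ contributes $O(|\epsilon|^\varsigma)$, because $|F(y')|\lesssim|y'-y|$. On the remaining region dominated convergence applies, and \eqref{diff} follows.
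\end{proof}

\subsection{Self-similar profiles}

Let $U\ge0$ be bounded and radially nonincreasing, with $0<\int|x|^{-\kappa}U\,dx<\infty$. Let $M$ be its mass function and $v=\G M$. We call $U$ a \emph{profile with exponent} $\beta>0$ if \eqref{ss} solves \eqref{radial}, that is,
\begin{equation}\label{profile}
(\beta-v)M'=\nu M,\qquad \nu=\kappa\beta-1 .
\end{equation}
If $U$ is a profile, so is $\mu^\sigma U(\mu x)$ for every $\mu>0$. The inverse logarithmic slope of the mass will play a central role. For any density we denote it by
\[
P=\frac{m}{\pa_ym}\ge\frac1d .
\]

\begin{lem}\label{lemprof}
If $U$ is a profile, then $\beta>1/\kappa$ and
\begin{equation}\label{affine}
P=\lambda-\ell\,\hat v,\qquad\text{with }\lambda=\beta/\nu>1/\kappa,\quad \ell=\lambda-1/d.
\end{equation}
Conversely, if $U$ is as above and \eqref{affine} holds with some $\lambda>1/\kappa$, then a constant multiple of $U$ is a profile with exponent $\lambda/(\kappa\lambda-1)$.

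Every profile is positive and belongs to $C^\infty(\R^d)$. It satisfies $P-1/d\sim C e^{2y}$ as $y\to-\infty$, for some $C>0$. As $|x|\to\infty$, we have $v\lesssim|x|^{-\delta}$ and
\begin{equation}\label{tail}
U(x)=C_U|x|^{-\alpha/\beta}\big(1+O(|x|^{-\delta})\big),\qquad C_U>0.
\end{equation}
\end{lem}

\begin{proof}
Since $v\to0$ at infinity, \eqref{profile} forces $\nu\ge0$. If $\nu=0$, then $v=\beta$ on a ball, contradicting $g>0$. Hence $\nu>0$, $U>0$ and $P=(\beta-v)/\nu$. Letting $y\to-\infty$, where $P\to1/d$, gives $A=\nu\ell$ and \eqref{affine}. For the converse, multiply $U$ by the constant that makes $A=\ell/(\kappa\lambda-1)$.

Let $\bar U(x)$ be the average of $U$ over the ball of radius $|x|$. As functions on $\R^d$,
\[
v(x)=\int_0^1h(\theta x)\theta^{d-1}d\theta,\qquad\log\frac{\bar U(x)}{U(0)}=\int_0^1\Big(\frac1{P(\theta x)}-d\Big)\frac{d\theta}\theta,\qquad U=\frac{\bar U}{dP}.
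\]
So $U$ has the local H\"older regularity of $h$. Convolution with $|x|^{\sigma-d}$ gains any number of derivatives less than $\sigma$, so $U$ is smooth by iteration. The expansion of $P$ follows from smoothness, radial symmetry and $g\gtrsim e^{2y}$ near $-\infty$.

Finally, $M'/M\to1/\lambda<\kappa$ at infinity, so $v=\G M$ decays exponentially in $y$. Integrating $M'/M=1/\lambda+O(v)$ gives \eqref{tail}, because $d-1/\lambda=\alpha/\beta$.
\end{proof}

\subsection{General strategy of the proofs}

On a profile, $P=\lambda-v/\nu$. Equivalently, the curve $y\mapsto(1/v,P/v)$ is a straight line of slope $\lambda$. For an arbitrary solution we therefore study the slope
\begin{equation}\label{defPi}
\Pi=\frac{\pa_y(P/v)}{\pa_y(1/v)}=P+\frac{v\,\pa_yP}{g}.
\end{equation}
The functions $1/v=\pa_ym/\pa_tm$ and $P/v=m/\pa_tm$ compare the two scaling symmetries of the equation with the time translation. As a result, $\Pi$ satisfies a linear nonlocal equation, and by Lemma~\ref{lemsign} its kernel is nonnegative when $\sigma\le2$. The scale-invariant bounds of Section 3 show that this equation mixes uniformly in time. Thus $\Pi$ converges to a constant near the singularity, which forces the solution to become self-similar.

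\section{Blow-up rate and absence of concentration}

In this section $2-d<a<2$ and $\rho^0$ is admissible. By Proposition~\ref{proplocal}, the solution is smooth and radially nonincreasing on a maximal interval $[0,T)$. We use the time variable
\[
\tau=\int_0^tA(t')\,dt',\qquad D_\tau=A^{-1}D=\pa_\tau-\hat v\,\pa_y .
\]
The central density is then $\rho_c=\rho(t,0)=\rho^0(0)e^{d\tau}$.

\subsection{Estimates on the flow near the singularity}

The first lemma says that particles pass through the quantiles of $\omega$ at a uniform speed.

\begin{lem}\label{lemlogit}
There is $c_0>0$ such that, wherever $0<\Omega<1$,
\begin{equation}\label{logit}
c_0\le D_\tau\log\frac\Omega{1-\Omega}\le\kappa,\qquad\text{and}\qquad c_0\le\frac{d}{d\tau}\log A\le\kappa.
\end{equation}
Consequently $T<\infty$, $\tau\to\infty$ as $t\uparrow T$, and $A\approx(T-t)^{-1}$.
\end{lem}

\begin{proof}
Along the flow, the weight $e^{-\kappa y}dm$ of each particle grows at the rate $\kappa\hat v$. Denoting expectation under $\omega$ by $\mathbb E$, we get
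\[
D_\tau\log\frac\Omega{1-\Omega}=\kappa\big(\mathbb E[\hat v\mid y'<y]-\mathbb E[\hat v\mid y'>y]\big),\qquad\frac d{d\tau}\log A=\kappa\,\mathbb E\hat v .
\]
The upper bounds follow from $0<\hat v<1$.

Define $y_\pm$ by $\Omega(y_-)=\frac14$ and $\Omega(y_+)=\frac34$. Since $\hat v$ decreases, both right-hand sides are at least $\frac\kappa4(\hat v(y_-)-\hat v(y_+))$. For the first one, compare with the conditional expectations on the two sides of the median.

By \eqref{omega}, $y_+-y_-\ge1/(2\sigma)$. Choose $L$ with $e^{-\sigma L}=\frac14$. The variable $Y-E$ lies in $[y_-,y_+]$ with probability $\frac12$, so $\pi([y_-,y_++L])\ge\frac14$. For $y'\in[y_-,y_++L]$, the interval $[y_--y',y_+-y']$ has length at least $1/(2\sigma)$ and meets $[-L,0]$. Hence $\Theta(y_--y')-\Theta(y_+-y')\ge c$. Integrating against $\pi$ gives $\hat v(y_-)-\hat v(y_+)\ge c$, which proves \eqref{logit}.

In the original time, $-\frac d{dt}A^{-1}\in[c_0,\kappa]$, so $T<\infty$. Then $\rho_c$ is unbounded by Proposition~\ref{proplocal}. Thus $\tau\to\infty$ and $A\to\infty$, and integration from $t$ to $T$ gives the rate.
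\end{proof}

Let $y_c(\tau)$ be the median of $\omega$, which we take as the logarithmic size of the singular core, and set
\[
\xi=y-y_c(\tau).
\]
Let $y_0(\tau)$ be the position of the particle starting at $y_c(0)$.

\begin{lem}\label{lemcore}
The following estimates hold uniformly in time.
\begin{enumerate}
\item[(a)] $A\approx\rho_ce^{\sigma y_c}\approx e^{-\kappa y_c}m(y_c)$. For $\xi\le0$ we have $\omega\approx e^{\sigma\xi}$ and $1-\hat v\lesssim e^{\delta\xi}$.
\item[(b)] The $\tau$-derivatives of $y_c$ and of $\log m(\tau,y_c)$ lie in $[-C,-c]$. For $\xi\ge0$ we have $c\le D_\tau\xi\le C$.
\item[(c)] $\hat v\lesssim e^{-\delta\xi}$ and $\hat g\gtrsim Z(\xi)$ everywhere, and $\omega\gtrsim e^{-C\xi}$ for $y_c\le y\le y_0$.
\item[(d)] If a particle is at $\xi\ge0$ at some time, then its position $y$ and the logarithm of its density change by at most $Ce^{-\delta\xi}$ afterwards.
\end{enumerate}
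\end{lem}

\begin{proof}
$\diamond$ \emph{The density in the core.} By Lemma~\ref{lemker}, $1-H(s)\lesssim\min(1,e^{2s})$. With \eqref{omega} we obtain, for $L\ge0$,
\[
1-\hat h(y)\lesssim e^{-2L}+\Omega(y+L)\le e^{-2L}+e^{\sigma L}\Omega(y).
\]
Optimizing in $L$ gives $1-\hat v\le1-\hat h\lesssim\Omega^{2/(2+\sigma)}$.

Consider the particle located at the median at time $\tau_1$. By \eqref{logit} it satisfies $\Omega\le e^{-c_0(\tau_1-\tau)}$ for $\tau\le\tau_1$, and it started in $\{y\le y_c(0)\}$, where $\rho^0\ge c$. Since
\begin{equation}\label{ratio}
D_\tau\log(\rho/\rho_c)=-d(1-\hat h),
\end{equation}
the ratio $\rho/\rho_c$ has decreased by at most a fixed factor along its path. By monotonicity, $\rho\approx\rho_c$ for $\xi\le0$. Together with $\Omega(y_c)=\frac12$, this gives (a).

$\diamond$ \emph{The motion of the median.} Differentiating $\Omega(\tau,y_c)=\frac12$ gives
\[
y_c'=-\hat v(y_c)-\frac{D_\tau\Omega}{\omega}(y_c),
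\]
and the last quotient lies in $[c,C]$ by \eqref{logit} and (a). Moreover,
\[
D_\tau\xi=-\hat v(y)-y_c',\qquad\frac d{d\tau}\log m(\tau,y_c)=\frac{\hat v(y_c)+y_c'}{P(y_c)},
\]
with $P(y_c)\approx1$. Since $\hat v$ is decreasing, (b) follows.

$\diamond$ \emph{The tails.} Take a particle in the support with $\xi\ge0$ at time $\tau$. Let $\tau_0$ be the time at which it crossed the median, or $\tau_0=0$ if it started outside the median. By (b) and the compactness of the support, $\xi\le C+C(\tau-\tau_0)$. By \eqref{logit}, $1-\Omega\le e^{-c_0(\tau-\tau_0)}$. Hence $1-\Omega\lesssim e^{-\delta\xi}$.

It follows that $\pi([y,\infty))\lesssim1-\Omega(y-1)\lesssim e^{-\delta\xi}$, and then $\hat v=\Theta*\pi\lesssim e^{-\delta\xi}$. We also have $\pi((-\infty,y])\le\Omega\lesssim e^{\sigma\xi}$. So $\pi$ gives mass at least $\frac12$ to a fixed bounded range of $\xi$, and $\hat g\gtrsim Z(\xi)$ by \eqref{gv}.

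If $y_c\le y\le y_0$, the particle did cross the median, and $\tau-\tau_0\lesssim\xi$ by (b). Then \eqref{ratio} gives $\rho\gtrsim\rho_ce^{-C\xi}$, which completes (c). Finally, (d) follows by integrating $\hat h\le\hat v\lesssim e^{-\delta\xi}$ along the path, using $D_\tau\xi\ge c$.
\end{proof}

\subsection{The mass at the blow-up time}

\begin{theo}\label{thmrate}
Let $2-d<a<2$ and let $\rho^0$ be admissible. Then $T<\infty$ and $(\Delta W*\rho)(t,0)\approx(T-t)^{-1}$. There are exponents $0<p_1\le p_2<2-a$ such that
\[
c\,r^{p_2}\le\lim_{t\uparrow T}\int_{|x|<r}\rho(t,x)\,dx\le C\,r^{p_1}\qquad\text{for }0<r\le1.
\]
In particular, no Dirac mass is present at time $T$.
\end{theo}

\begin{proof}
The first assertions are in Lemma~\ref{lemlogit}. The mass $m(t,y)$ increases with $t$; call its limit $m_T(y)$. By Lemma~\ref{lemcore}(d) there is a fixed $L$ such that the particle located at $y_c(\tau)+L$ at time $\tau$ never reaches $y_c(\tau)$. Since $\pa_y\log m\le d$, we obtain
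\[
m_T(y_c(\tau))\approx m(\tau,y_c(\tau))\approx A\,e^{\kappa y_c(\tau)}.
\]
Now $y_c$ decreases to $-\infty$ with $-y_c\le C+C\tau$. The upper bound follows from $m(\tau,y_c)\lesssim e^{-c\tau}$, and the lower bound from $A\gtrsim e^{c_0\tau}$.
\end{proof}

\section{Existence and uniqueness of the profile}

\subsection{Existence for all singular potentials}

\begin{theo}\label{thmex}
For every $d\ge1$ and $2-d<a<2$, there is a smooth positive profile with exponent $\beta>1/(2-a)$.
\end{theo}

\begin{proof}
We look for $M=e^{\kappa y+f(y)}$. Given $L,L'$ large, let $\mathcal C$ be the set of concave functions $f$ on $\R$ such that
\[
f\le f(0)=0,\qquad-\kappa\le f'\le\sigma,\qquad f(-L)\le-1,\qquad f(L')\le-1.
\]
This set is nonempty, convex, and compact for locally uniform convergence. For $f\in\mathcal C$, the density $s_d^{-1}e^{f-\sigma y}(\kappa+f')$ associated with $M$ is nonincreasing and has $A<\infty$. Thus $\hat v$ is well defined and decreasing. Put $I_f=\int e^f$ and
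\[
Q(y)=I_f\,(1-\hat v(y))=\int\Big(1-\frac{\chi(y-y')}\kappa\Big)e^{f(y')}dy'.
\]
Define $\tilde f$ by $\tilde f(0)=0$ and
\[
\tilde f'=\frac1{\tilde P}-\kappa,\qquad\tilde P(y)=\frac1d+\Big(\frac1\kappa-\frac1d\Big)\frac{Q(y)}{Q(0)}.
\]
Then $\tilde f$ is concave, $\tilde f'(0)=0$ and $-\kappa\le\tilde f'\le\sigma$. It remains to check the last two conditions defining $\mathcal C$. In doing so, $c$ and $C$ are independent of $f$, $L$ and $L'$.

$\diamond$ \emph{Two estimates on $Q$.} Since $1-\chi/\kappa-\one_{(0,\infty)}$ is integrable and $e^f\le1$,
\begin{equation}\label{Q1}
\Big|Q(y)-\int_{-\infty}^ye^f\Big|\le C.
\end{equation}
Next, $\kappa I_f\,\omega=(\kappa+f')e^f$ and $\sigma\pi=\sigma\omega-\omega'$. Therefore, as measures,
\[
\sigma\kappa I_f\,\pi=\big((\sigma-f')(\kappa+f')-f''\big)e^f.
\]
Either $f'\ge-\kappa/2$ on $(0,1)$, or $-f''$ gives mass at least $\kappa/2$ to $[0,1]$. In both cases $I_f\,\pi([0,1])\ge c$. By \eqref{gv},
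\begin{equation}\label{Q2}
Q'\ge c\quad\text{on }[-1,1].
\end{equation}

$\diamond$ \emph{Invariance of $\mathcal C$.} Define $L_f\in[1/\sigma,L]$ by $f(-L_f)=-1$. Concavity and \eqref{Q1} give $Q(0)\le CL_f$. For $L\ge2$, \eqref{Q1} and \eqref{Q2} give
\[
Q(0)-Q(-L/2)\ge\max\Big(c,\frac{L_f}{2e}-C\Big)\ge cL_f.
\]
Thus $\tilde f'\ge c$ on $[-L,-L/2]$, and $\tilde f(-L)\le-1$ once $L$ is fixed large enough. Moreover $Q(1)/Q(0)\ge1+c/L$, so $\tilde f'\le-c/L$ on $[1,\infty)$. Hence $\tilde f(L')\le-1$ for $L'$ large enough.

$\diamond$ \emph{Conclusion.} The functions $e^f$, $f\in\mathcal C$, have uniform exponential tails, so $f\mapsto\tilde f$ is continuous. By the Schauder--Tychonoff theorem it has a fixed point. This fixed point satisfies $P=\tilde P$, which is \eqref{affine} with
\[
\lambda=\frac1d+\frac{1/\kappa-1/d}{1-\hat v(0)}>\frac1\kappa .
\]
Since $Q$ decays exponentially as $y\to-\infty$, the function $1/P-d$ is integrable there, so the density is bounded. Lemma~\ref{lemprof} completes the proof.
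\end{proof}

\subsection{Uniqueness for $a\le4-d$}

\begin{theo}\label{thmuniq}
Let $2-d<a<2$ and $a\le4-d$. Then all profiles have the same exponent $\beta=\beta(d,a)$, and any two of them are related by $U_1(x)=\mu^\sigma U_2(\mu x)$ for some $\mu>0$.
\end{theo}

\begin{proof}
Take two profiles, labelled so that $\lambda_1\ge\lambda_2$. By \eqref{affine}, $P_i$ increases from $1/d$ to $\lambda_i$, and
\begin{equation}\label{shape}
\frac{g_i}{v_i}=\frac{P_i'}{\lambda_i-P_i}.
\end{equation}
Both \eqref{affine} and \eqref{shape} are preserved when $M_1$ is replaced by $bM_1(\cdot+s)$ with $b>0$, $s\in\R$. It suffices to show that $M_1=M_2$ after such a replacement. Indeed, then $\lambda_1=\lambda_2$, and the relation $A=\nu\ell$ for the original profiles ties $b$ to $s$.

$\diamond$ \emph{Parametrization by the slope.} For $1/d<p<\lambda_i$, let
\[
y_i(p)=P_i^{-1}(p),\qquad n_i(p)=\log M_i(y_i(p)),\qquad f_i(p)=p\,n_i(p)-y_i(p).
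\]
The inverse function $Y_i$ of $\log M_i$ is convex, and $f_i$ is its Legendre transform. In particular, $f_i'=n_i$ and $n_i'=1/(pP_i'(y_i))$. On $(1/d,\lambda_2)$ define
\[
\Lambda=\lambda_2(n_1-n_2)-(y_1-y_2).
\]
A direct computation gives
\begin{equation}\label{Lambda}
\Lambda=(\lambda_2-p)^2\Big(\frac{f_1-f_2}{\lambda_2-p}\Big)',\qquad\Lambda'=(\lambda_2-p)(n_1'-n_2').
\end{equation}
By the expansions at the origin in Lemma~\ref{lemprof}, $y_1-y_2$ and $n_1-n_2$ have finite limits as $p\downarrow1/d$. So $\Lambda$ extends continuously to $p=1/d$.

We claim that we may assume $\Lambda$ attains its supremum at some $p_0\in[1/d,\lambda_2)$. If $\lambda_1>\lambda_2$, then $n_1'$ is bounded near $\lambda_2$, while $n_2'\gtrsim(\lambda_2-p)^{-1}$ by \eqref{shape} and \eqref{gv}. So $\Lambda$ decreases near $\lambda_2$. If $\lambda_1=\lambda_2$, then $\lambda_i\log M_i-y$ converges as $y\to\infty$, since its derivative is $O(v_i)$. So $\Lambda$ is continuous on $[1/d,\lambda_2]$, and its maximum or its minimum is attained in $[1/d,\lambda_2)$. Exchanging the two profiles if necessary proves the claim.

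The replacement of $M_1$ adds arbitrary constants to $y_1$ and $n_1$. We use it to make $y_1-y_2$ and $n_1-n_2$ vanish at $p_0$. Then $\Lambda\le0$. By \eqref{Lambda}, $f_1\ge f_2$ for $p<p_0$ and $f_1\le f_2$ for $p_0<p<\lambda_2$. Recall that $Y_i(n)=\max_p(pn-f_i(p))$, the maximum being attained where $n_i(p)=n$. With $y_*=y_2(p_0)\in[-\infty,\infty)$, we deduce that
\begin{equation}\label{cross}
M_1\ge M_2\quad\text{for }y<y_*,\qquad M_1\le M_2\quad\text{for }y>y_*.
\end{equation}

$\diamond$ \emph{The case $p_0>1/d$.} Here $\Lambda'(p_0)=0$, so $P_1'(y_*)=P_2'(y_*)$. By \eqref{shape}, $g_1/v_1\le g_2/v_2$ at $y_*$, that is, $(v_1/v_2)'(y_*)\ge0$. On the other hand, \eqref{diff} for the second profile gives
\[
\Big(\frac{v_1}{v_2}\Big)'(y_*)=\int\Gamma_2(y_*,y')\,(M_1-M_2)(y')\,dy'.
\]
By Lemma~\ref{lemsign} and \eqref{cross}, the right-hand side is negative unless $M_1\equiv M_2$.

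$\diamond$ \emph{The case $p_0=1/d$.} Now $M_1\le M_2$ everywhere. The two densities agree at the origin, and $P_i-1/d\sim Ce^{2y}$ with the same $C>0$. In particular, $M_1-M_2=O(e^{(d+2)y})$. We have
\[
(A_2-v_2)-(A_1-v_1)=\frac\sigma d\int\big(\chi(y-y')-\kappa\big)e^{-\kappa y'}(M_1-M_2)(y')\,dy'.
\]
The region $y'>y$ contributes a nonpositive amount, by Lemma~\ref{lemker}(ii). The region $y'<y$ contributes $O(e^{(2+\sigma)y})$. Since $A_i-v_i=A_i(P_i-1/d)/\ell_i$, dividing by $e^{2y}$ and letting $y\to-\infty$ gives $A_2/\ell_2\le A_1/\ell_1$. As $\ell_1\ge\ell_2$, we get $A_2\le A_1$. But $A_i=\frac{\sigma\kappa}d\int e^{-\kappa y}M_i\,dy$ and $M_1\le M_2$, so $M_1\equiv M_2$.
\end{proof}

\section{Convergence to the profile for $a\le4-d$}

From now on $\sigma\le2$ and $\rho^0$ is admissible. We keep the notation of Section 3. Let $y_1(\tau)$ be the position of the particle starting at $y_c(0)-1$. Since $v$ decreases in $y$, we have $y_0-y_1\ge1$. Both particles have reached the median after a finite time $\tau$, so they stay in a compact set by Lemma~\ref{lemcore}(d). We call $[y_1,y_0]$ the \emph{strip}. In the strip, $\xi\ge c\tau-C$.

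\subsection{Estimates on the slope and related terms}

For $y\le y_0$ the density is positive and the slope $\Pi$ in \eqref{defPi} is smooth. We write
\[
\psi=\pa_y(1/v)=g/v^2,\qquad N=\pa_tm=v\,\pa_ym .
\]

\begin{lem}\label{lemstrip}
We have $g\gtrsim e^{2(y-y_0)}$ for $y\le y_0$. In the strip, $v\approx1$, $P\approx1$ and $|\Pi|\le C$. On each compact subinterval of $[0,T)$, $\Pi$ is bounded on $\{y\le y_0\}$.
\end{lem}

\begin{proof}
The density increases along particles, so $\rho\ge c$ for $y\le y_0$. It vanishes outside a fixed ball. Hence $A\pi$ gives mass at least $c$ to a bounded interval to the right of $y_0$, and \eqref{gv} gives the bound on $g$.

In the strip $m\approx1$, and therefore $\rho\approx1$ and $P\approx1$. Also $v\approx1$ by \eqref{vG}. Moreover $\pa_yP=1-P(d+\pa_y\rho/\rho)$ is bounded there by Proposition~\ref{propgrad}. So $\Pi$ is bounded in the strip. For the last claim, note that before time $T$ the function $P$ is smooth and radial near the origin, so that $\pa_yP=O(e^{2y})$.
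\end{proof}

\begin{prop}\label{propeq}
For $y\le y_1$,
\begin{equation}\label{Pieq}
D_\tau\Pi(y)=\int_{-\infty}^{y_0}k(y,z)\big(\Pi(z)-\Pi(y)\big)\,dz+S(y),
\end{equation}
where $k\ge0$ and $S$ have the following properties.
\begin{enumerate}
\item[(a)] $\int k(y,z)\,dz$ is bounded on each compact subinterval of $[0,T)$.
\item[(b)] $k(y,z)\lesssim\big(1+(z-y)^{\varsigma-1}\big)e^{-\delta\xi(z)}$ for $z>\max(y,y_c)$.
\item[(c)] For each $L>0$ there is $c_L>0$ such that, for all large $\tau$, $k(y,z)\ge c_L$ whenever $\xi(y)\le L$ and $L+1\le\xi(z)\le L+2$.
\item[(d)] $|S|\lesssim e^{-\delta\tau}(1+|\Pi(y)|)$.
\end{enumerate}
\end{prop}

\begin{proof}
$\diamond$ \emph{Derivation of \eqref{Pieq}.} For a constant $\lambda_*$, let $\varphi=(P-\lambda_*)/v$. From $Dm=0$ we get $DP=-P\,\pa_yv$, and hence
\[
D\varphi=-\frac{\lambda_*\pa_yv+\varphi\,\pa_tv}{v}.
\]
Now $v=\G m$, $\pa_tv=\G N$ and $\pa_yv=\G(\pa_ym)-\kappa v$. Therefore
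\begin{equation}\label{phieq}
D\varphi=\frac{\G(m-\lambda_*\pa_ym)-\varphi\,\G N}{v}+\kappa\lambda_*-1.
\end{equation}
Fix a point $(t,y)$ and choose $\lambda_*=\Pi(t,y)$. Since $\pa_y\varphi=(\Pi-\lambda_*)\psi$, at this point we have $\pa_y\varphi=0$ and $\pa_yD\varphi=\psi\,D\Pi$. Differentiating \eqref{phieq} and using \eqref{diff}, we find
\[
\psi(y)\,D\Pi(y)=\int\Gamma(y,y')F(y')\,dy',\qquad F=m-\lambda_*\pa_ym-\varphi(y)N.
\]
Here \eqref{diff} applies because $m-\lambda_*\pa_ym=N\varphi$ on $(-\infty,y_0]$, so that $F(y)=0$. The same identity gives
\[
F(y')=N(y')\int_y^{\min(y',y_0)}\big(\Pi(z)-\Pi(y)\big)\psi(z)\,dz+\one_{\{y'>y_0\}}F_0(y'),
\]
where $F_0=m-\lambda_*\pa_ym-\varphi(y_0)N$. By Fubini's theorem and the signs in Lemma~\ref{lemsign}, we obtain \eqref{Pieq} with
\[
k(y,z)=\frac{\psi(z)}{A\psi(y)}\times
\begin{cases}
\int_z^\infty\Gamma(y,y')N(y')\,dy',&z>y,\\[3pt]
\int_{-\infty}^z|\Gamma(y,y')|N(y')\,dy',&z<y,
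\end{cases}
\]
and $S=\frac1{A\psi(y)}\int_{y_0}^\infty\Gamma(y,y')F_0(y')\,dy'$. For later use, Lemma~\ref{lemker}(i) gives
\begin{equation}\label{Gfar}
\frac{\Gamma(y,y')}{\psi(y)}\lesssim e^{-\kappa y'}\Big(1+e^{2(y-y')}\frac{v(y)}{g(y)}\Big)\qquad\text{for }y'\ge y+1.
\end{equation}

$\diamond$ \emph{Proof of} (a). On a compact time interval, $\psi\approx e^{2y}$ and $v\approx1$ for $y\le y_0$. Also $N\lesssim e^{dy'}$, and $N$ vanishes for large $y'$. Thus
\[
\int k(y,z)\,dz\lesssim\int|\Gamma(y,y')|\,N(y')\,|e^{2(y'-y)}-1|\,dy'.
\]
By \eqref{Gfar} and Lemma~\ref{lemker}(i), the integrand is at most $C(1+|y-y'|^{\varsigma-1})e^{\sigma y'}$. This proves (a), and also justifies the use of Fubini's theorem.

$\diamond$ \emph{Proof of} (b). By \eqref{vlow},
\[
\int_z^\infty e^{-\kappa y'}N\,dy'\lesssim v(z)A(1-\Omega(z))\lesssim v(z)^2.
\]
So for $z\ge\max(y+1,y_c)$, \eqref{Gfar} gives
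\[
k(y,z)\lesssim\hat g(z)+\hat v(y)\,e^{2(y-z)}\frac{\hat g(z)}{\hat g(y)}.
\]
We have $\hat g(z)\lesssim e^{-\delta\xi(z)}$. If $\xi(y)\le0$, then $\hat g(y)\gtrsim e^{2\xi(y)}$, and the second term is $O(\hat g(z))$. If $\xi(y)\ge0$, then by \eqref{harnack} and Lemma~\ref{lemcore}(c) the second term is at most
\[
Ce^{-\delta\xi(y)}\min\big(1,e^{2(y-z)+\kappa\xi(y)}\big).
\]
Using $\min(1,X)\le X^\eta$ with a small $\eta>0$, we bound this by $Ce^{-\delta\xi(z)}$ with a smaller $\delta$.

If $\max(y,y_c)<z<y+1$, then $\psi(z)\approx\psi(y)\approx\psi(y+1)$. The part $y'>y+1$ of the integral defining $k$ contributes $O(k(y,y+1))$. On $z<y'<y+1$ we have
\[
\Gamma N\lesssim(y'-y)^{\varsigma-2}A\,\omega(y')\lesssim(y'-y)^{\varsigma-2}A\,e^{-\delta\xi(z)}.
\]
Integrating this bound completes the proof of (b).

$\diamond$ \emph{Proof of} (c). For $y'>y$ we have $\Gamma\ge j\,\psi(y)$ and $\chi(y-y')\ge\kappa$. Since $A\psi\ge\hat g$,
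\[
k(y,z)\ge\kappa\,\hat g(z)\int_z^{z+1}\hat v\,\omega\,dy'.
\]
For large $\tau$ we have $y_c+L+3\le y_1$. Then Lemma~\ref{lemcore}(c) and $\hat v\ge\hat g/d$ bound the right-hand side from below.

$\diamond$ \emph{Proof of} (d). By Lemma~\ref{lemstrip}, $|F_0|\lesssim(1+|\lambda_*|)(m+\pa_ym)$ on $[y_0,\infty)$. So \eqref{Gfar} gives
\[
|S|\lesssim(1+|\Pi(y)|)\Big(\frac1A+\hat v(y)\frac{e^{2(y-y_0)}}{g(y)}\Big).
\]
If $\xi\le0$, then $g\gtrsim Ae^{2\xi}$, and the last term is $O(1/A)$. If $\xi\ge0$, we use both $g\gtrsim e^{2(y-y_0)}$ and $g\gtrsim Ae^{-\kappa\xi}$. The last term is then at most $Ce^{-\delta\xi}\min(1,e^{\kappa\xi}/A)\lesssim A^{-\eta}$ for a small $\eta>0$. Since $A\gtrsim e^{c_0\tau}$, (d) follows.
\end{proof}

We can now show that the slope becomes constant in the core. We write $\xi_+=\max(\xi,0)$.

\begin{prop}\label{propmix}
There are $\lambda\in\R$ and $\varepsilon,\vartheta>0$ such that
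\[
|\Pi-\lambda|\lesssim e^{-\vartheta\tau+\varepsilon\xi_+}\qquad\text{for }y\le y_0.
\]
\end{prop}

\begin{proof}
$\diamond$ \emph{A uniform bound.} Let $B_0$ solve $B_0'=Ce^{-\delta\tau}(1+B_0)$, with the constants of Proposition~\ref{propeq}(d). Choose $B_0(0)$ larger than $|\Pi|$ at time zero and in the strip. Put $\mathcal E(\tau)=\sup_{y\le y_0}(|\Pi|-B_0)_+$, which is locally bounded by Lemma~\ref{lemstrip}.

Fix a compact time interval. Wherever $\pm\Pi>B_0$, equation \eqref{Pieq} and Proposition~\ref{propeq}(a) give $D_\tau(\pm\Pi-B_0)\le C'\mathcal E$, with $C'$ depending on the interval. The regions $\{y\le y_1\}$ and $[y_1,y_0]$ are transported by the flow. Integrating along particles and applying Gronwall's lemma therefore gives $\mathcal E=0$. Since $B_0$ is bounded, $|\Pi|\le C$ and $|S|\lesssim e^{-\delta\tau}$.

$\diamond$ \emph{Choice of parameters.} Let $V=e^{\varepsilon\xi_+}$, with $\varepsilon$ smaller than the exponent in Proposition~\ref{propeq}(b). That estimate and Lemma~\ref{lemcore}(b) provide $C_1,c_1>0$ such that
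\[
\int k(y,z)\big(V(z)-V(y)\big)_+dz\le C_1,\qquad D_\tau V\ge c_1\varepsilon V\,\one_{\{\xi>0\}}.
\]
Choose in turn $L>0$, $k_0$ and $b$ so that
\[
c_1\varepsilon e^{\varepsilon L}\ge8C_1,\qquad 0<k_0\le\min\big(c_L,\tfrac14c_1\varepsilon e^{-2\varepsilon}\big),\qquad b=\frac{k_0}{2C_1}.
\]
Then take $\vartheta>0$ so small that $\vartheta\le c_1\varepsilon/4$, that $\vartheta(1+be^{\varepsilon L})\le k_0/4$, that $|S|\lesssim e^{-\vartheta\tau}$, and that $e^{-\vartheta\tau}V\ge c$ in the strip.

$\diamond$ \emph{Subtracting an average.} Let $I=[y_c+L+1,y_c+L+2]$. Choose $\tau_L$ so that, for $\tau\ge\tau_L$, Proposition~\ref{propeq}(c) holds and $I$ lies to the left of $y_1$. Define $\bar\Pi(\tau)$ by
\[
\bar\Pi'=k_0\Big(\int_I\Pi\,dz-\bar\Pi\Big),\qquad\bar\Pi(\tau_L)=0,
\]
and set $w=\Pi-\bar\Pi$, a bounded function. The kernel $\tilde k=k-k_0\one_{\{\xi(y)\le L\}}\one_I(z)$ satisfies $0\le\tilde k\le k$, and \eqref{Pieq} becomes
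\[
D_\tau w=\int\tilde k\,\big(w(z)-w(y)\big)dz-k_0w\,\one_{\{\xi\le L\}}-k_0\one_{\{\xi>L\}}\int_Iw\,dz+S.
\]

$\diamond$ \emph{The barrier.} Let $B=C_*e^{-\vartheta\tau}(1+bV)$ and
\[
\mathcal R=D_\tau B-\int\tilde k\,\big(B(z)-B(y)\big)dz+k_0B\,\one_{\{\xi\le L\}}-k_0\one_{\{\xi>L\}}\int_IB\,dz.
\]
For $\xi\le L$,
\[
\frac{e^{\vartheta\tau}\mathcal R}{C_*}\ge k_0-bC_1-\vartheta(1+be^{\varepsilon L})\ge\frac{k_0}4 .
\]
For $\xi>L$,
\[
\frac{e^{\vartheta\tau}\mathcal R}{C_*}\ge bV\big(c_1\varepsilon-\vartheta-k_0e^{2\varepsilon}\big)-\vartheta-bC_1-k_0\ge4bC_1-\frac{7k_0}4=\frac{k_0}4 .
\]
Take $C_*$ so large that $\mathcal R\ge|S|$, and that $|w|\le B$ at time $\tau_L$ and in the strip. Wherever $\pm w>B$, we then have
\[
D_\tau(\pm w-B)\le\Big(k_0+\int k\,dz\Big)\sup_{y\le y_0}(|w|-B)_+.
\]
As in the first step, Gronwall's lemma gives $|w|\le B$. In particular, $|\bar\Pi'|=k_0|\int_Iw|\lesssim e^{-\vartheta\tau}$. So $\bar\Pi$ converges at this rate to some $\lambda$, and the result follows.
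\end{proof}

\subsection{Proof of the convergence result}

\begin{theo}\label{thmconv}
Let $2-d<a<2$ and $a\le4-d$. Let $U$ and $\beta=\beta(d,a)>1/(2-a)$ be given by Theorems~\ref{thmex} and~\ref{thmuniq}, and put $\alpha=(d+a-2)\beta+1$. For every admissible $\rho^0$ there are $\mu,\delta>0$ such that \eqref{result} holds as $(t,x)\to(T,0)$. In particular, for some $C_0>0$,
\[
\lim_{t\uparrow T}\rho(t,x)=C_0|x|^{-\alpha/\beta}\big(1+O(|x|^\delta)\big)\quad\text{as }x\to0,\qquad d+a-2<\frac\alpha\beta<d.
\]
\end{theo}

\begin{proof}
Let $\lambda$ be given by Proposition~\ref{propmix}, and put $\ell=\lambda-1/d$. We integrate the identity $\pa_y\big((P-\lambda)/v\big)=(\Pi-\lambda)\psi$ from $-\infty$, where $P=1/d$ and $v=A$. After multiplication by $v$, this gives
\begin{equation}\label{almost}
P-\frac1d=\big(\ell+O(e^{-\vartheta\tau+\varepsilon\xi_+})\big)(1-\hat v),\qquad y\le y_0.
\end{equation}
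Since $P\ge1/d$, we have $\ell\ge0$. If $\ell=0$, then $m(y_c+L)/m(y_c)\to e^{dL}$ for every $L>0$. But this ratio is $O(e^{\kappa L})$ by \eqref{vlow} and Lemma~\ref{lemcore}(a), and $\kappa<d$. Hence $\ell>0$.

$\diamond$ \emph{The size of the core.} Let $\bar\rho$ be the average of $\rho$ over $\{|x|<e^y\}$, and let $X=\log(\rho_c/\bar\rho)$. Then
\[
D_\tau X=d(1-\hat v),\qquad\pa_yX=\frac dP\Big(P-\frac1d\Big).
\]
By \eqref{almost} and Lemma~\ref{lemcore}(a), $X\lesssim e^{\delta\xi}$ for $\xi\le0$. By \eqref{vlow} and Lemma~\ref{lemcore}(a), $X\ge\sigma\xi-C$. So for large $\tau$ the equation $X=1$ defines a curve $y_*(\tau)$ with $|y_*-y_c|\le C$. Along this curve, \eqref{almost} yields
\[
y_*'=-\hat v-\frac{P(1-\hat v)}{P-1/d}=-\frac\lambda\ell+O(e^{-\vartheta\tau}).
\]
Consequently the variable $\zeta=y+\lambda\tau/\ell$ satisfies $\zeta=\xi+O(1)$.

$\diamond$ \emph{Convergence of the rescaled solution.} Let $\tilde M(\tau,\zeta)=e^{\tau/\ell}m(\tau,y)$. By \eqref{radial} and \eqref{almost},
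\[
\pa_\tau\log\tilde M=\frac{P-\lambda+\ell\hat v}{\ell P}=O(e^{-\vartheta\tau+\varepsilon\zeta_+})\qquad\text{for }y\le y_0.
\]
Fix $\theta\in(0,\lambda/\ell)$ so small that $\varepsilon\theta\le\vartheta/2$, and that $\zeta\le\theta\tau+1$ implies $y\le y_0$ for large $\tau$. Integrating in time, we find a positive function $M$ such that
\begin{equation}\label{Mconv}
\tilde M(\tau,\zeta)=M(\zeta)\big(1+O(e^{-\vartheta\tau/2})\big)\qquad\text{for }\zeta\le\theta\tau+1.
\end{equation}
By homogeneity, $v=e^{(\kappa\lambda-1)\tau/\ell}\,\G\tilde M$. Lemma~\ref{lemcore}(a) and \eqref{Mconv} give $\G\tilde M(-\infty)\approx1$. Then \eqref{vlow} and Lemma~\ref{lemcore} give $e^{-\kappa\zeta}\tilde M\lesssim e^{-\delta|\zeta|}$, and the same bound holds for $M$.

Together with \eqref{Mconv}, this shows that $e^{-\kappa\zeta}(\tilde M-M)$ is $O(e^{-\delta\tau})$ in $L^1\cap L^\infty$. Since $\chi\in L^1+L^\infty$, we get $\G\tilde M=\G M+O(e^{-\delta\tau})$ uniformly. Put $A_\infty=\G M(-\infty)$. By \eqref{almost},
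\[
P=\lambda-\frac{\ell\,\G M(\zeta)}{A_\infty}+O(e^{-\delta\tau})\qquad\text{for }\zeta\le\theta\tau+1.
\]
Hence $M$ is $C^1$ and satisfies $M/M'=\lambda-\ell\,\G M/A_\infty$. Its density $\tilde U$ satisfies
\begin{equation}\label{rhoconv}
e^{-d\tau}\rho(t,e^{-\lambda\tau/\ell}x)=\tilde U(x)\big(1+O(e^{-\delta\tau})\big)\qquad\text{for }\log|x|\le\theta\tau+1.
\end{equation}
In particular, $\tilde U$ is bounded and radially nonincreasing.

$\diamond$ \emph{Return to the original time.} We have $A=A_\infty e^{(\kappa\lambda-1)\tau/\ell}(1+O(e^{-\delta\tau}))$, so $\kappa\lambda>1$ by \eqref{logit}. Put
\[
\nu=\frac1{\kappa\lambda-1},\qquad\beta=\lambda\nu,\qquad\alpha=d\nu\ell=\sigma\beta+1,\qquad T_0=\frac{\nu\ell}{A_\infty}.
\]
Then
\[
T-t=\int_\tau^\infty\frac{d\tau'}{A}=T_0\,e^{-\tau/(\nu\ell)}\big(1+O(e^{-\delta\tau})\big).
\]
The function $U_*(x)=T_0^\alpha\,\tilde U(T_0^\beta x)$ has $A=\nu\ell$ and satisfies \eqref{affine}. It is therefore a profile with exponent $\beta$. By Theorem~\ref{thmuniq}, $\beta=\beta(d,a)$ and $U_*(x)=\mu^\sigma U(\mu x)$ for some $\mu>0$.

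Let $\rho_*$ be the self-similar solution \eqref{ss} with profile $U_*$. By \eqref{affine}, the function $\log U_*=\log(M_*/P_*)-dy+\mathrm{const}$ is Lipschitz in $y$. So \eqref{rhoconv} gives
\begin{equation}\label{inner}
\rho=\rho_*\big(1+O(e^{-\delta\tau})\big)\qquad\text{for }\zeta\le\theta\tau+1.
\end{equation}
Since $e^{-\tau}$ is comparable to a positive power of $T-t$, this proves \eqref{result} in that region.

$\diamond$ \emph{The outer region.} Suppose now that $\zeta>\theta\tau$ and that $|x|=e^y$ is small. Then $\tau'=-y/(\lambda/\ell-\theta)$ is large and less than $\tau$. At time $\tau'$ the point $y$ has $\zeta=\theta\tau'$. The particle located at $y$ at time $\tau$ was at some $y'\ge y$ at time $\tau'$. Lemma~\ref{lemcore}(d) gives
\[
y'-y=O(e^{-\delta\tau'}),\qquad\rho(\tau,y)=\rho(\tau',y')\big(1+O(e^{-\delta\tau'})\big).
\]
We may apply \eqref{inner} at $(\tau',y')$. By \eqref{tail}, both $\rho_*(\tau',y')$ and $\rho_*(\tau,y)$ equal $C_{U_*}|x|^{-\alpha/\beta}(1+O(e^{-\delta\tau'}))$. Since $e^{-\tau'}$ is a positive power of $|x|$, \eqref{result} follows.

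For $x\ne0$, the limit of $\rho(t,x)$ exists by Lemma~\ref{lemcore}(d) and Proposition~\ref{propgrad}. Its expansion follows from \eqref{result} and \eqref{tail}.
\end{proof}

\begin{rem}
Theorem~\ref{thmconv} determines which Lebesgue norms blow up. Put $p_*=d\beta/\alpha\in(1,d/\sigma)$. Then $\|\rho(t)\|_{L^p}$ stays bounded for $p<p_*$, and $\|\rho(t)\|_{L^p}\approx(T-t)^{d\beta/p-\alpha}$ for $p>p_*$. The theorem also gives the Jacobian determinant of the flow at the origin, $\rho^0(0)/\rho(t,0)\approx(T-t)^\alpha$. This is the quantity that the method of \cite{CCCC} approximates by the relative volume of its central particle.
\end{rem}

\appendix
\section{Propagation of regularity and monotonicity}

Here $2-d<a<2$ and $\rho^0$ is admissible. The first statement is known \cite{BLR,CCH,BGL}. We recall the argument because the second statement uses the same equation.

\begin{prop}\label{proplocal}
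There is a unique smooth compactly supported solution of \eqref{main} on a maximal interval $[0,T)$. It is radially nonincreasing and its support stays in a fixed ball. If $T<\infty$, then $\rho(t,0)$ is unbounded.
\end{prop}

\begin{proof}
Cut off $W$ far from the origin, so that $\nabla W,D^2W\in L^1$. Then $\|u\|_{C^{k+1}}\lesssim\|\rho\|_{C^k}$, and iteration along characteristics gives a unique local smooth solution. It is radial by uniqueness. Its velocity points inwards on the support, so the cut-off is never seen. By interpolation, $\|\rho\|_{C^k}$ grows at a rate at most $C_k\|\rho\|_{L^\infty}\|\rho\|_{C^k}$. Thus the solution continues as long as it is bounded.

Let $w=-\pa_y\rho$. Differentiating $D\rho=h\rho$ and using Lemma~\ref{lemker}(iii), whose formula is linear in $\rho$, we get
\begin{equation}\label{weq}
Dw=(h+\pa_yv)\,w+s_d\,\rho\int(-H')(y-y')\,e^{\sigma y'}w(y')\,dy'.
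\end{equation}
The kernel is nonnegative and integrable. Gronwall's lemma applied to $\sup_yw_-$ shows that $w\ge0$.
\end{proof}

\begin{prop}\label{propgrad}
There are $K,C>0$ such that $e^{Ky}|\pa_y\rho|\le C$ on $[0,T)\times\R$.
\end{prop}

\begin{proof}
Let $K>d$ and $f=e^{Ky}w$. Let $\mathcal W$ be the supremum of $f$ over $[0,t]\times\R$ for some $t<T$. We split the integral in \eqref{weq} at $|y-y'|=1/K$ and multiply by $e^{Ky}$.

The near part contributes at most $C\rho e^{\sigma y}\mathcal W\le C_2v\mathcal W$ by \eqref{vlow}, where $C_2$ does not depend on $K$. On the far part $-H'\le C_KZ$, so by \eqref{gv} it contributes at most $C_Ke^{Ky}\rho\,g\le C_Kv$. Here we used that $e^{dy}\rho$ is bounded by a multiple of the total mass and that the support is bounded. Since $h+\pa_yv\le dv$, we obtain
\[
Df\le v\big(-(K-d)f+C_2\mathcal W+C_K\big).
\]
Choose $K=d+2C_2$. Integrating along particles gives $\mathcal W\le\max\big(\sup f(0,\cdot),\ \mathcal W/2+C\big)$. This bounds $\mathcal W$ independently of $t$.
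\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} G. I. Barenblatt, \emph{Scaling, Self-Similarity, and Intermediate Asymptotics}, Cambridge University Press, 1996.

\bibitem{BCP} D. Benedetto, E. Caglioti and M. Pulvirenti, A kinetic equation for granular media, \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 31 (1997), 615--641.

\bibitem{BCL} A. L. Bertozzi, J. A. Carrillo and T. Laurent, Blow-up in multidimensional aggregation equations with mildly singular interaction kernels, \emph{Nonlinearity} 22 (2009), 683--710.

\bibitem{BGL} A. L. Bertozzi, J. B. Garnett and T. Laurent, Characterization of radially symmetric finite time blowup in multidimensional aggregation equations, \emph{SIAM J. Math. Anal.} 44 (2012), 651--681.

\bibitem{BLL} A. L. Bertozzi, T. Laurent and F. L\'eger, Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions, \emph{Math. Models Methods Appl. Sci.} 22 (2012), 1140005.

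\bibitem{BLR} A. L. Bertozzi, T. Laurent and J. Rosado, $L^p$ theory for the multidimensional aggregation equation, \emph{Comm. Pure Appl. Math.} 64 (2011), 45--83.

\bibitem{CCCC} M. Campos Pinto, J. A. Carrillo, F. Charles and Y.-P. Choi, Convergence of a linearly transformed particle method for aggregation equations, arXiv:1507.07405.

\bibitem{CCH} J. A. Carrillo, Y.-P. Choi and M. Hauray, The derivation of swarming models: mean-field limit and Wasserstein distances, in \emph{Collective Dynamics from Bacteria to Crowds}, Springer, 2014, 1--46.

\bibitem{CDFLS} J. A. Carrillo, M. Di Francesco, A. Figalli, T. Laurent and D. Slep\v{c}ev, Global-in-time weak measure solutions and finite-time aggregation for nonlocal interaction equations, \emph{Duke Math. J.} 156 (2011), 229--271.

\bibitem{Dong} H. Dong, The aggregation equation with power-law kernels: ill-posedness, mass concentration and similarity solutions, \emph{Comm. Math. Phys.} 304 (2011), 649--664.

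\bibitem{FM} R. L. Frank and R. W. Matzke, Minimizers for an aggregation model with attractive--repulsive interaction, arXiv:2307.13769.

\bibitem{HM} M. Hairer and J. C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011, 109--117.

\bibitem{HQWW} D. Huang, X. Qin, X. Wang and D. Wei, Self-similar finite-time blowups with smooth profiles of the generalized Constantin--Lax--Majda model, \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{HB1} Y. Huang and A. L. Bertozzi, Self-similar blowup solutions to an aggregation equation in $\R^n$, \emph{SIAM J. Appl. Math.} 70 (2010), 2582--2603.

\bibitem{HB2} Y. Huang and A. L. Bertozzi, Asymptotics of blowup solutions for the aggregation equation, \emph{Discrete Contin. Dyn. Syst. Ser. B} 17 (2012), 1309--1331.

\bibitem{HWB} Y. Huang, T. P. Witelski and A. L. Bertozzi, Anomalous exponents of self-similar blow-up solutions to an aggregation equation in odd dimensions, \emph{Appl. Math. Lett.} 25 (2012), 2317--2321.

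\bibitem{KPP} A. N. Kolmogorov, I. G. Petrovskii and N. S. Piskunov, \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique, \emph{Bull. Univ. \'Etat Moscou, S\'er. Int. A} 1 (1937), 1--25.

\bibitem{MEK} A. Mogilner and L. Edelstein-Keshet, A non-local model for a swarm, \emph{J. Math. Biol.} 38 (1999), 534--570.

\end{thebibliography}
\end{document}
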